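# Maximal Estimates for Fourier Sums Associated to Lacunary Polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be the convex polygon, symmetric about both axes, whose vertices in the first quadrant are $e^{i\pi 2^{-j}}$, $j\ge1$. We show that the Carleson operator

$$C_Pf(x)=\sup_{t>0}\Big|\int_{tP}\hat f(\xi)e^{2\pi i x\cdot\xi}\,d\xi\Big|$$

obeys

$$\|C_Pf\|_{L^p(\mathbb R^2)}\lesssim_p\|f\|_{L^p(\mathbb R^2)},\qquad 1<p<\infty .$$

Consequently the Fourier series of every function in $L^p(\mathbb T^2)$, $p>1$, converges almost everywhere when summed over the dilates of $P$. This answers Lacey's question whether Fourier series can be summed over a polygon with infinitely many sides. Other lacunary polygons are treated as well.

## 1. Introduction

The theorem of Carleson and Hunt [3, 13] has one planar version for each compact convex set $P$ with the origin in its interior. It concerns the partial integrals

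$$S_tf(x)=\int_{tP}\hat f(\xi)e^{2\pi i x\cdot\xi}\,d\xi$$

and their maximal function $C_Pf=\sup_{t>0}|S_tf|$. When $P$ has finitely many sides, C. Fefferman [9] proved that $C_P$ is bounded on $L^p$ for $1<p<\infty$. See also Sjölin [24], and Dabhi [8] for variational bounds. Fefferman's argument rests on the identity

$$S_tf(x)=\sum_j\int_{\xi\in\Gamma_j,\ \xi\cdot v_j\le t}\hat f(\xi)e^{2\pi i x\cdot\xi}\,d\xi ,$$

where $\Gamma_j$ is the sector over the $j$-th side and $v_j$ is a normal to that side. Each term is controlled by a one-dimensional Carleson operator, so a polygon with $N$ sides receives the $L^2$ bound $O(\sqrt N)$. For the disc, $S_1$ is already unbounded when $p\ne2$ [10], and the case $p=2$ is the spherical summation problem.

Between these cases lies the question, raised by Lacey [16, "Fourier Series in Two Dimensions, Part IV"], whether Fourier series can be summed over some polygon with infinitely many sides. Following a suggestion of Mockenhaupt, he proposes the polygon in the abstract. Its indicator is an $L^p$ multiplier for $1<p<\infty$, by work of Córdoba and R. Fefferman [7] and of Nagel, Stein and Wainger [18]. Littlewood–Paley theory then controls the supremum over $t\in2^{\mathbb Z}$. To our knowledge, the full supremum has not been bounded on any $L^p$, for this or any other polygon with infinitely many sides. We prove in Theorem 8 that

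$$\|C_Pf\|_p\lesssim_{p,P}\|f\|_p,\qquad 1<p<\infty,$$

for a class of lacunary polygons that includes Lacey's.

The plan comes from Kesler's work on degenerate simplex operators [15]. There a Christ–Kiselev martingale structure [5] is adapted to a suitably chosen function, and each generation is estimated by a square function. The decay of the mass of a cell then pays for the loss from the number of cells. We build a spatially localized structure of this kind in Theorem 4. Theorems 5 and 6 use the transversality of the normals to show that, on each cell, all sides but one contribute little. The generations are summed in Theorem 7.

Several other ideas are borrowed. Partitions adapted to a variation norm appear in Coifman, Rubio de Francia and Semmes [6], and our mass is controlled by the variational Carleson theorem [19]. Exponential square function bounds were applied to maximal multipliers by Grafakos, Honzík and Seeger [11]. The truncation in Theorem 7 follows Ossiander's chaining argument [20].

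## 2. Maximal Estimates

### 2.1. Preliminaries

We first recall how a martingale structure bounds $C_P$, for any $P$, on the Wiener spaces used in [15]. The argument is that of [5]. Let $2<p<\infty$ and $\|\hat f\|_{p'}=1$, and set

$$\gamma(t)=\int_{tP}|\hat f|^{p'},\qquad E^m_j=\gamma^{-1}\big([j2^{-m},(j+1)2^{-m})\big).$$

Write $S_Ef$ for the increment of $S_tf$ over an interval $E$. The binary expansion of $\gamma(t)$ expresses $S_tf$ as a sum of such increments, at most one from each generation $m$. By the Hausdorff–Young inequality,

$$\|C_Pf\|_p\le\sum_{m\ge0}\Big(\sum_j\|S_{E^m_j}f\|_p^p\Big)^{1/p}\le\sum_{m\ge0}2^{m(1/p-1/p')}<\infty .$$

To reach $L^p$ data we let the cells depend on $x$. The contributions of different sides behave like martingale differences in $x_2$, and this will replace Hausdorff–Young. However, the cells must be chosen before the signs of these differences are seen. Indeed, in a sum $\sum_k\pm 1_{t>t_k}$ whose thresholds are chosen by bisection according to the earlier signs, a single $t$ can collect all the plus signs and no others. We therefore adapt the cells to an *averaged* mass, and prove afterwards that the actual mass of a cell is small, apart from one side.

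**Definition 1.** A *lacunary arc* is the closure of a polygonal line with consecutive vertices $e^{i\theta_j}$, $j\ge0$, where $\theta_j>0$ and

$$\kappa\le\theta_{j+1}/\theta_j\le1-\kappa$$

for some $\kappa>0$. Rotations and reflections of such arcs are also called lacunary arcs. A *lacunary polygon* is a compact convex set, with the origin in its interior, whose boundary is a finite union of segments and lacunary arcs.

**Definition 2.** For $v\in\mathbb R^2\setminus\{0\}$ and $t\in\mathbb R$, let $S^v_t$ and $T_t$ be the Fourier multipliers with symbols

$$1_{\xi\cdot v<t}\qquad\text{and}\qquad m_t(\xi)=\frac12+\frac1\pi\arctan\frac{t-\xi_1}{\xi_2^2}.$$

For $l\in\mathbb Z$, let $T^l_t$ have symbol $m_{2^{-l}t}(2^{-l}\xi)$. For a sector or union of sectors $\Gamma$, put $f_\Gamma=(1_\Gamma\hat f)^\vee$.

We use three known results.

**Theorem 1** ([3, 12, 13, 14, 19]). *Let $\mathcal S_th=(1_{(-\infty,t)}\hat h)^\vee$ on $\mathbb R$.*

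1) *The operator $\sup_t|\mathcal S_th|$ is bounded on $L^p$ for $1<p<\infty$. So is*
$$C^\sharp h(y)=\sup_{t,\epsilon}\Big|\int_{\epsilon<|s|<1/\epsilon}e^{2\pi its}h(y-s)\frac{ds}s\Big| .$$

2) *The operator $\sup_t|\mathcal S_th|$ is bounded on $L^2(w)$ for $w\in A_2$, with norm controlled by the $A_2$ constant.*

3) *The $3$-variation $\sup_{t_0<t_1<\cdots}\big(\sum_j|\mathcal S_{t_{j+1}}h-\mathcal S_{t_j}h|^3\big)^{1/3}$ is bounded on $L^2$.*

These statements apply to $S^v_t$ on lines parallel to $v$.

**Theorem 2** ([7, 18]). *Let $0<\theta_{j+1}\le(1-\kappa)\theta_j$, $\theta_0\le1$ and $1<p<\infty$. The maximal operator over segments in the directions $e^{i\theta_j}$ is bounded on $L^p(\mathbb R^2)$. If $\Gamma_j=\{\theta_{j+1}<\arg\xi<\theta_j\}$, then*

$$\Big\|\Big(\sum_j|f_{\Gamma_j}|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p .$$

By duality, $\|f_\Gamma\|_p\lesssim\|f\|_p$ uniformly over unions $\Gamma$ of these sectors.

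Fix a translate of the dyadic grid in the variable $x_2$. Let $\mathcal V_n$ consist of the measurable subsets of $\mathbb R^2$ whose vertical sections are unions of grid intervals of length $2^n$. Let $\mathbb E_n$ average in $x_2$ over these intervals, and put $\Delta_k=\mathbb E_{k-1}-\mathbb E_k$. A *$k$-difference* is a function that is a multiple of the Haar function on each vertical grid segment of length $2^k$. Every $\Delta_kh$ is a $k$-difference.

**Theorem 3** ([1, 4]). *Let $y_k$ be a $k$-difference for each $k$ in a finite set. Suppose they all vanish outside a set $U$ that belongs to $\mathcal V_k$ for each such $k$. Then for $R,\epsilon>0$,*

$$\Big|\Big\{\max_n\Big|\sum_{k\le n}y_k\Big|>R\epsilon,\ \ \sum_k|y_k|^2\le2\epsilon^2\Big\}\Big|\le Ce^{-cR^2}|U| .$$

This is the exponential inequality for dyadic martingales, applied on vertical lines.

### 2.2. Statement and Proof of Maximal Estimates

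Fix an open interval $\Omega$ of length $4$. The letters $E,J$ denote open subintervals of $\Omega$. The letter $\omega$ denotes an open dyadic subinterval, obtained from $\Omega$ by repeated bisection.

**Definition 3.** A *mass with bound $V$* on $\mathbb R$ or $\mathbb R^2$ is a measurable function $a(x,J)\ge0$ that increases with $J$, tends to $0$ uniformly as $|J|\to0$, and satisfies

$$\sum_Ja(x,J)^3\le V(x)^3$$

for every family of disjoint intervals. We abbreviate $a(\cdot,J)$ to $a(J)$.

A *filtration* is a family of $\sigma$-algebras $\mathcal F_\omega$ that depend only on $|\omega|$ and increase with $|\omega|$. The conditional expectations are denoted by $\mathbb A_\omega$. Below they are always averages over segments or rectangles.

A pair $(J,\omega)$ is *anchored in $E$* if $J\subset E\cap\omega$, and $J$ and $\omega$ have a common endpoint lying in $E$.

Every $E$ contains the midpoint of the smallest dyadic interval containing it. This point splits $E$ into two parts $J^\pm$ and that dyadic interval into two halves $\omega^\pm$. Both pairs $(J^\pm,\omega^\pm)$ are anchored in $E$. We keep this notation throughout.

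**Theorem 4.** *Given a mass, a filtration and $\delta>0$, one can select at each $x$ finitely many intervals $\omega$, whose endpoints we call cut points, so that the following hold.*

1) *If $E$ contains no cut point at $x$, then $\mathbb A_\omega[a(J)^2](x)\le\delta$ for every $(J,\omega)$ anchored in $E$.*

2) *The intervals selected at $x$ contain pairwise disjoint intervals $J_\omega\subset\omega$ with $\mathbb A_\omega[a(J_\omega)^2](x)>\delta$.*

3) *Fix an integer $N\ge1$. Order the selected intervals by increasing length, breaking ties from left to right, and call the first $N$ early. Let $U_\omega$ be the set where $\omega$ is early. Then $U_\omega\in\mathcal F_\omega$ and*
$$\sum_\omega|U_\omega|\le\delta^{-1}N^{1/3}\|V\|_2^2 .$$
*The set where more than $N$ intervals are selected has measure at most $\delta^{-1}N^{-2/3}\|V\|_2^2$.*

*Proof.* Work from short intervals to long ones, starting at a length below which $a^2\le\delta$ everywhere. For an endpoint $e$ of $\omega$, let $J_e$ be the largest open subinterval of $\omega$ that has $e$ as an endpoint and misses all shorter intervals selected at $x$. It may be empty, in which case its mass is $0$. Select $\omega$ if $\mathbb A_\omega[a(J_e)^2](x)>\delta$ for one of the two endpoints, and let $J_\omega$ be that $J_e$, preferring the left one.

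By induction, the selection of $\omega$, its rank and the choice of $J_\omega$ are $\mathcal F_\omega$-measurable. Property 2) holds by construction.

For 1), let $e\in E$ be the common endpoint. Since $e$ is not a cut point, $\omega$ was not selected. Suppose $J$ met a shorter selected interval $\omega'$. As $J$ contains no endpoint of $\omega'$, we would have $J\subset\omega'\subset\omega$. Then $e$ would be an endpoint of $\omega'$, which is impossible. Hence $J\subset J_e$, and 1) follows.

For 3), measurability and Hölder's inequality give

$$\delta\sum_\omega|U_\omega|\le\int\sum_\omega1_{U_\omega}(x)\,a(x,J_\omega)^2\,dx\le N^{1/3}\|V\|_2^2 .$$

Finally, $\sum_\omega1_{U_\omega}=N$ wherever more than $N$ intervals are selected. ∎

We next pass from averaged mass to actual mass. On $\mathbb R$ we use the filtration generated by the dyadic intervals of length $1/|\omega|$. Call a mass *regular* if it is continuous in the endpoints of $J$, and $a(J)\le a(J')+a(J'')$ whenever a point splits $J$ into $J'$ and $J''$.

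**Theorem 5.** *Let $a$ and $h$ be regular masses on $\mathbb R$. Assume that $a$ has bound $V$ and that*

$$a(y',J)\le Ka(y,J)\qquad\text{for }|y-y'|\le1/|J| .\tag{1}$$

*Call $E$ light at $y$ if $\mathbb A_\omega[h(J)^2](y)\le\delta$ for all $(J,\omega)$ anchored in $E$. Put*

$$a^*(y)=\sup\{a(y,E):\ E\text{ is light at }y,\ \ h(y,E)^2>\delta^{1/2}\},$$

*with $\sup\emptyset=0$. Then $\|a^*\|_2^2\lesssim_K\delta^{1/5}\|V\|_2^2$.*

*Proof.* Intervals with rational endpoints suffice in these definitions, so $a^*$ is measurable. Since $a^*\le V$, we may assume $\delta\le1$. Write $\nu=h^2$.

STEP 1: Let $c\in\Omega$ be an endpoint of $\omega$, and let $I$ be a dyadic interval of length $1/|\omega|$. We claim that

$$\big|\{y\in I:\ \nu(y,E)>\delta^{1/2}\text{ for some }E\ni c\text{ that is light at }y\}\big|\le32\,\delta^{1/2}|I| .\tag{2}$$

Let $\omega_0$ be the dyadic interval of length $|\omega|$ with left endpoint $c$. Let $\omega_0\subset\omega_1\subset\dots\subset\omega_L=\Omega$ be its ancestors, with right endpoints $r_n$, and write $\mathbb A_n=\mathbb A_{\omega_n}$. Define $\sigma(y)$ as the least $n$ with $\mathbb A_n[\nu((c,r_n))](y)>\delta$, and as $L$ if there is none. This stopping time partitions $I$ into dyadic intervals $I'$.

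Let $E\ni c$ be light at $y$, with right endpoint $b$. We show that

$$\mathbb A_{\sigma}[\nu((c,b))](y)\le8\delta .\tag{3}$$

If $r_n<b$, then $((c,r_n),\omega_n)$ is anchored in $E$, so stopping does not occur at $n$. Thus $b\le r_\sigma$. If $\sigma=0$, then $((c,b),\omega_0)$ is anchored in $E$, and (3) follows.

If $\sigma\ge1$, then $\mathbb A_{\sigma-1}[\nu((c,r_{\sigma-1}))](y)\le\delta$. If moreover $b>r_{\sigma-1}$, then $r_{\sigma-1}$ is the midpoint of $\omega_\sigma$. In that case $(r_{\sigma-1},b)$ and the right half of $\omega_\sigma$ form an anchored pair, so $\mathbb A_{\sigma-1}[\nu((r_{\sigma-1},b))](y)\le\delta$. In either case $\mathbb A_{\sigma-1}[\nu((c,b))](y)\le4\delta$. Since $\mathbb A_n\le2\mathbb A_{n-1}$ on nonnegative functions, (3) follows.

For each stopping interval $I'$, let $b(I')$ be the largest $b$ for which $\nu((c,b))$ has mean at most $8\delta$ on $I'$. By (3), the part of any light $E\ni c$ to the right of $c$ is contained in $(c,b(I'))$ when $y\in I'$. Its $\nu$-value is therefore bounded by a function independent of $E$, with mean at most $8\delta$ on $I$. The same holds to the left of $c$. Regularity and Chebyshev's inequality give (2).

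STEP 2: Fix $\alpha>0$ and apply Theorem 4 to $a$ with threshold $(\alpha/2K)^2$. If $a(y,E)>\alpha$, then $a(y,J^\pm)>\alpha/2$ for one sign. By (1) and property 1), $E$ contains a cut point at $y$. By (1) and property 2), at most $(2K^2V(y)/\alpha)^3$ intervals are selected at $y$. In particular,

$$\sum_\omega|U_\omega|\le N\,|\{2K^2V\ge\alpha\}| .$$

Apply (2) to the endpoints of each $\omega$ and the dyadic intervals making up $U_\omega$. This yields

$$|\{a^*>\alpha\}|\le|\{2K^2V\ge N^{1/3}\alpha\}|+64N\delta^{1/2}|\{2K^2V\ge\alpha\}| .$$

Integrating against $\alpha\,d\alpha$ gives $\|a^*\|_2^2\lesssim_K(N^{-2/3}+N\delta^{1/2})\|V\|_2^2$. Take $N=\lceil\delta^{-3/10}\rceil$. ∎

We now define the sums to which $C_P$ will be reduced. A *$k$-window* is a dyadic subinterval of $\Omega$ of length $4^{-k}$.

**Definition 4.** Let $k$ range over a finite set of nonnegative integers. Suppose that:

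- $v_k=\rho_k(1,s_k)$, where $\frac12\le\rho_k\le1$, $s_k\simeq2^{-k}$, and $s_k\le s_i/2$ for $i<k$;
- $g_k\in L^2(\mathbb R^2)$, and on the support of $\hat g_k$ one has $|\xi|\le4$, $\xi_2\simeq2^{-k}$ and $|\xi\cdot v_k-\xi_1|\lesssim4^{-k}$;
- $\chi_k:\overline\Omega\to[0,1]$ has Lipschitz constant $O(4^k)$ and vanishes at the endpoints of all $k$-windows.

The associated *model sum* is $Z(t)=\sum_kd_k(t)$, where

$$d_k(t)=\chi_k(t)\,\Delta_kD_k(t),\qquad D_k(t)=(S^{v_k}_t-T_t)g_k .$$

We write $G=\big(\sum_k\sup_{t\in\Omega}|d_k(t)|^2\big)^{1/2}$ and $\|g\|^2=\sum_k\|g_k\|_2^2$.

All these functions are continuous in $t$, uniformly in $x$. Constants in the next two theorems depend only on those implicit in Definition 4. We put $\operatorname{osc}_EF=\sup_{t,t'\in E}|F(t)-F(t')|$.

**Theorem 6.** *For every integer $m\ge1$ there are finite sets $\mathcal M_m(x)\subset\Omega$ of dyadic points, and a set $B_m\subset\mathbb R^2$, with the following properties.*

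1) *If $c$ is not an endpoint of a $k$-window, then $\{x:c\in\mathcal M_m(x)\}\in\mathcal V_k$.*

2) *$\int\#\mathcal M_m(x)\,dx\lesssim2^{40m}\|g\|^2$ and $|B_m|\lesssim2^{-2m}\|g\|^2$.*

3) *If $x\notin B_m$ and $E\cap\mathcal M_m(x)=\emptyset$, there is an index $k^*=k^*(x,E)$ such that, at $x$,*
$$\sum_{k\ne k^*}(\operatorname{osc}_Ed_k)^2\le C_1^2\,2^{-2m}.$$

*Proof.* Let $w_k(z)=2^{-k}(1+2^{-k}|z|)^{-2}$, and let $*$ denote convolution in $x_2$. Then $|\Delta_kF|\lesssim|F|*w_k$. Moreover, $|F|*w_k$ changes by at most a bounded factor under vertical shifts of size $O(2^k)$.

STEP 1: *The rough mass.* Set

$$a_k(J)=\big(\operatorname{osc}_{t\in J}S^{v_k}_tg_k\big)*w_k .$$

By Theorem 1 and Minkowski's inequality, this is a regular mass with a bound $V_k$ satisfying $\|V_k\|_2\lesssim\|g_k\|_2$. Minkowski's inequality also shows that $a=(\sum_ka_k^2)^{1/2}$ is a mass with bound $(\sum_kV_k^2)^{1/2}$.

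For $t'<t''$ we have the Stieltjes integral identity

$$(S^{v_k}_{t''}-S^{v_k}_{t'})g_k(x+yv_k)=\int_{t'}^{t''}e^{2\pi iyt}\,d_t\,S^{v_k}_tg_k(x).$$

Integration by parts shows that the oscillation over $J$ at $x+yv_k$ is at most $1+2\pi|y||J|$ times the oscillation at $x$. Hence

$$a_k\big(x+y(1,s_k)+(0,z),J\big)\simeq a_k(x,J)\qquad\text{for }|y|\lesssim1/|J|,\ |z|\lesssim2^k .\tag{4}$$

STEP 2: *The smooth mass.* For a $k$-window $W$, put

$$\beta_{k,W}=\Big(\sup_{t\in\overline W}\big(|D_k(t)|+4^{-k}|\partial_tT_tg_k|\big)\Big)*w_k .$$

Let $\beta_k(J)$ be the maximum of $\beta_{k,W}$ over the $k$-windows meeting $J$. Considering $|J|\le4^{-k}$ and $|J|>4^{-k}$ separately, we obtain

$$\operatorname{osc}_Jd_k\lesssim a_k(J)+\min(1,4^k|J|)\,\beta_k(J).\tag{5}$$

We claim that $\sum_W\|\beta_{k,W}\|_2^2\lesssim\|g_k\|_2^2$. Let $W^*$ be a sufficiently large fixed concentric dilate of $W$, and let $g_{k,W}$ be the part of $g_k$ with $\xi_1\in W^*$. Since $|\xi\cdot v_k-\xi_1|\lesssim4^{-k}$, for $t\in\overline W$ we have

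$$D_k(t)=S^{v_k}_tg_{k,W}+(r_t\hat g_k)^\vee,\qquad r_t=1_{\xi_1<\inf W^*}-m_t .$$

On the support of $\hat g_k$, for $j=0,1,2$,

$$4^{-jk}|\partial_t^jr_t(\xi)|\lesssim\big(1+4^k\operatorname{dist}(\xi_1,W)\big)^{-1}.$$

Use Carleson's theorem for $g_{k,W}$. For the terms with symbols $r_t$ and $4^{-k}\partial_tr_t$, use Plancherel's theorem and the inequality

$$\sup_W|F|^2\lesssim|W|^{-1}\int_W\big(|F|^2+|W|^2|F'|^2\big).$$

The result is

$$\|\beta_{k,W}\|_2^2\lesssim\int|\hat g_k(\xi)|^2\big(1+4^k\operatorname{dist}(\xi_1,W)\big)^{-2}d\xi ,$$

and summing over $W$ proves the claim.

Now define

$$b(J)^2=\sum_k\min(1,4^k|J|)\,\beta_k(J)^2 .$$

For disjoint intervals $J$ meeting a given $k$-window, $\sum_J\min(1,4^k|J|)\le3$. Thus $b$ is a mass with bound $(3\sum_{k,W}\beta_{k,W}^2)^{1/2}$, whose $L^2$ norm is $O(\|g\|)$.

STEP 3: *The cut points.* Put $n(\omega)=\lfloor\log_4(1/|\omega|)\rfloor$. For $\sigma\in\{0,\frac13\}$, let $\mathcal D^\sigma$ be the dyadic grid of intervals $2^n(j+(-1)^n\sigma+[0,1))$. Any interval shorter than $2^n/3$ lies in an interval of length $2^n$ from one of these grids.

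Let $\mathcal F^\sigma_\omega$ be generated by the rectangles $I\times I'$, where $I\in\mathcal D^\sigma$ has length $C_0/|\omega|$ and $I'$ is a vertical grid interval of length $2^{n(\omega)}$. Here $C_0$ is a large fixed power of $2$. Write $\mathbb A^\sigma_\omega$ for the averages.

Apply Theorem 4 three times, with $\delta=2^{-20m}$ and $N=\delta^{-3}$: to $a$ with each of the two filtrations $\mathcal F^\sigma_\omega$, and to $b$ with the filtration $\mathcal V_{n(\omega)}$. Let $\mathcal M_m(x)$ consist of the endpoints in $\Omega$ of all early intervals.

A point that is not an endpoint of a $k$-window can be an endpoint of $\omega$ only if $|\omega|<4^{-k}$. Then $n(\omega)\ge k$, so all three $\sigma$-algebras lie in $\mathcal V_k$. This proves 1). Theorem 4 also gives

$$\int\#\mathcal M_m\lesssim\delta^{-2}\|g\|^2 .$$

Outside a set $B'$ of measure $O(\delta\|g\|^2)$, every selected interval is early.

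STEP 4: *Transversality.* Let $J\subset\omega$, $L=1/|\omega|$ and $i<k$. We claim that

$$\frac1L\int_{-L}^La_i\big(x+y(1,s_k),J\big)^2dy\lesssim\sum_\sigma\mathbb A^\sigma_\omega[a_i(J)^2](x).\tag{6}$$

Write

$$(1,s_k)=\frac{s_k}{s_i}(1,s_i)+\Big(1-\frac{s_k}{s_i}\Big)(1,0).$$

Since $1-s_k/s_i\in[\frac12,1]$, estimate (4) and a change of variable bound the left side of (6) by a constant times

$$\frac1L\int_{-L}^La_i\big(x+(y,0),J\big)^2dy .\tag{7}$$

Let $|z|\le2^{n(\omega)}\le L^{1/2}$. If $L^{1/2}\le2^i$, then (4) allows a shift by $(0,z)$. Otherwise $|z/s_i|\lesssim L$, and (4) allows a shift by $(z/s_i,z)$. In both cases (7) is at most a constant times

$$\frac1L\int_{-CL}^{CL}a_i\big(x+(y,z),J\big)^2dy ,$$

with $C$ independent of $C_0$. Average over those $z$ for which $x_2+z$ lies in the same grid interval of length $2^{n(\omega)}$ as $x_2$. This proves (6) when $C_0>6C$.

STEP 5: *Conclusion.* Let $x\notin B'$ and $E\cap\mathcal M_m(x)=\emptyset$. For each $k$, put $h_k=(\sum_{i<k}a_i^2)^{1/2}$. Restrict $a_k$ and $h_k$ to the lines of slope $s_k$, parametrized by the first coordinate.

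Sum (6) over $i<k$ and use property 1) of Theorem 4. This shows that, on the line through $x$, the interval $E$ is light at $x$ for $h_k$, with parameter $C_2\delta$. By (4), $a_k$ satisfies (1). Let $a_k^*$ be the function defined on each line by Theorem 5 with this parameter. By Fubini's theorem,

$$\sum_k\|a_k^*\|_2^2\lesssim\delta^{1/5}\|g\|^2=2^{-4m}\|g\|^2 .$$

Therefore $B_m=B'\cup\{\sum_k(a_k^*)^2>2^{-2m}\}$ satisfies 2).

Suppose now that $x\notin B_m$. Let $k^*$ be the largest index with $h_{k^*}(x,E)^2\le(C_2\delta)^{1/2}$. It exists because $h_k=0$ for the smallest index. For $k>k^*$ we have $a_k(x,E)\le a_k^*(x)$. Hence

$$\sum_{k\ne k^*}a_k(x,E)^2\le(C_2\delta)^{1/2}+2^{-2m}.\tag{8}$$

Finally, let $(J,\omega)$ be either of the pairs $(J^\pm,\omega^\pm)$, and put $n=n(\omega)$. Since $\beta_k(J)$ is essentially constant on vertical segments of length $2^k$,

$$\beta_k(J)^2\lesssim\max(1,2^{n-k})\,\mathbb E_n[\beta_k(J)^2].$$

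Also $2^{n-k}\le(4^k|J|)^{-1/2}$. Consequently, at $x$,

$$\sum_k\min(1,4^k|J|)^2\beta_k(J)^2\lesssim\mathbb E_n[b(J)^2]\le\delta .\tag{9}$$

Apply (5) to $J^+$ and $J^-$. Then (8) and (9) give 3). ∎

**Theorem 7.** *There is a constant $C$ such that, for every model sum, every $\lambda>0$ and every integer $A\ge1$,*

$$\Big|\Big\{\sup_{t\in\Omega}|Z(t)|>C\sqrt A\,\lambda,\ \ G\le\lambda\Big\}\Big|\lesssim2^{-A}\lambda^{-2}\|g\|^2 .$$

*Proof.* By homogeneity, take $\lambda=1$. Set $\mathcal N_{A-1}=\{\inf\Omega\}$ and $\epsilon_{A-1}=2$. For $m\ge A$, set

$$\mathcal N_m(x)=\mathcal N_{m-1}(x)\cup\mathcal M_m(x),\qquad\epsilon_m=C_12^{-m}.$$

These nested partitions form our martingale structure. Let $\pi_mt$ be the largest point of $\mathcal N_m(x)$ not exceeding $t$. Let $\lfloor t\rfloor_k$ be the largest endpoint of a $k$-window not exceeding $t$. We write $\vee$ for the maximum and $[z]_m=z1_{|z|\le\epsilon_m}$.

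Call $x$ *good* if $G(x)\le1$ and $x\notin\bigcup_{m\ge A}B_m$. The union has measure $O(2^{-A}\|g\|^2)$. At a good point, for all $t$ and all $m\ge A-1$, the interval $E_m(t)=(\pi_mt,t)$ satisfies

$$\sum_{k\ne k^*}(\operatorname{osc}_{E_m(t)}d_k)^2\le\epsilon_m^2\quad\text{for some }k^* .\tag{10}$$

For $m=A-1$ this follows from $G\le1$, and otherwise from Theorem 6.

STEP 1: *Splitting into generations.* Fix a good $x$ and $t\in\Omega$, and put

$$e_{k,m}=d_k\big(\pi_{m+1}t\vee\lfloor t\rfloor_k\big)-d_k\big(\pi_mt\vee\lfloor t\rfloor_k\big).$$

Let $m_k$ be the least $m$ with $\operatorname{osc}_{E_m(t)}d_k>\epsilon_m$, or $\infty$ if there is none. Since $G\le1$, we have $m_k\ge A$. By (10), each finite value of $m_k$ occurs for at most one $k$.

For $m<m_k$ we have $e_{k,m}=[e_{k,m}]_m$. Since $d_k(\lfloor t\rfloor_k)=0$, these terms telescope to $d_k(t)$ when $m_k=\infty$. When $m_k<\infty$, their sum differs from $d_k(t)$ by at most

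$$\operatorname{osc}_{E_{m_k}(t)}d_k\le\operatorname{osc}_{E_{m_k-1}(t)}d_k\le\epsilon_{m_k-1}.$$

The remaining truncated terms are each at most $\epsilon_m$ in size. Summing over $k$ gives

$$\Big|Z(t)-\sum_{m\ge A-1}\sum_k[e_{k,m}]_m\Big|\le\sum_{M\ge A}\ \sum_{m\ge M-1}\epsilon_m\lesssim1 .\tag{11}$$

STEP 2: *One generation.* For a dyadic point $c\in\Omega$, define on all of $\mathbb R^2$

$$y^{c,m}_k=1_{\{c\in\mathcal N_{m+1}\}}\Big[d_k(c)-d_k\big(\pi_mc\vee\lfloor c\rfloor_k\big)\Big]_m .$$

If $c=\lfloor c\rfloor_k$, this function vanishes. Otherwise $(\lfloor c\rfloor_k,c]$ contains no endpoint of a $k$-window. By Theorem 6, both the set $\{c\in\mathcal N_{m+1}\}$ and the function $\pi_mc\vee\lfloor c\rfloor_k$ are then $\mathcal V_k$-measurable. As $z\mapsto[z]_m$ is odd, $y^{c,m}_k$ is a $k$-difference.

At good points, (10) gives $\sum_k|y^{c,m}_k|^2\le2\epsilon_m^2$, because the truncation bounds the term $k^*$. Apply Theorem 3 with $R=C_3\sqrt{m+1}$ and $C_3$ large, and sum over $c$. We find that

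$$\max_c\max_n\Big|\sum_{k\le n}y^{c,m}_k\Big|\le C_3\sqrt{m+1}\,\epsilon_m\tag{12}$$

at all good points outside a set of measure at most

$$C2^{-41m}\sum_{c\in\Omega}|\{c\in\mathcal N_{m+1}\}|\lesssim2^{-m}\|g\|^2 .$$

STEP 3: *Summation.* In Step 1, take $c=\pi_{m+1}t$, so that $\pi_mc=\pi_mt$. If $c\le\lfloor t\rfloor_k$, then $e_{k,m}=0$. Otherwise $\lfloor c\rfloor_k=\lfloor t\rfloor_k$ and $[e_{k,m}]_m=y^{c,m}_k$. Since $\lfloor t\rfloor_k$ increases with $k$, the sum $\sum_k[e_{k,m}]_m$ is either zero or one of the sums in (12).

Thus, at all good points outside a set of measure $O(2^{-A}\|g\|^2)$, estimates (11) and (12) give

$$\sup_{t\in\Omega}|Z(t)|\lesssim1+\sum_{m\ge A-1}\sqrt{m+1}\,\epsilon_m\lesssim\sqrt A .\qquad∎$$

**Theorem 8 (Main Theorem).** *Let $P$ be a lacunary polygon and $1<p<\infty$. Then*

$$\|C_Pf\|_p\lesssim_{p,P}\|f\|_p\qquad\text{for }f\in L^2\cap L^p(\mathbb R^2).$$

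*For $F\in L^p(\mathbb T^2)$, the sums $S_tF(x)=\sum_{n\in tP\cap\mathbb Z^2}\hat F(n)e^{2\pi in\cdot x}$ satisfy the same maximal inequality and converge to $F$ almost everywhere as $t\to\infty$.*

*Proof.* STEP 1: *Geometry.* Split $\hat f$ into the sectors over the finitely many segments and arcs of $\partial P$. A segment is handled by Theorem 1, as in [9]. For an arc, rotate, reflect and remove finitely many sides, so that the vertices are $e^{i\theta_j}$ with $\theta_0\le1/8$. In the sector $\Gamma_j$, the condition $\xi\in tP$ reads $\xi\cdot v_j\le t$, where

$$v_j=\frac{(\cos\alpha_j,\sin\alpha_j)}{\cos\frac12(\theta_j-\theta_{j+1})},\qquad\alpha_j=\frac{\theta_j+\theta_{j+1}}2 .$$

For $\xi\in\Gamma_j$ with $\frac14\le|\xi|\le4$, we have $\theta_j\lesssim\xi_2\le4\theta_j$ and $|\xi\cdot v_j-\xi_1|\lesssim\theta_j^2$.

Split the indices into $O_\kappa(1)$ residue classes, along each of which $\theta_j$ and $\alpha_j$ decrease by a factor of at least $4$. Within one class, relabel by the integer $k\ge0$ with $2^{-k-4}<\theta_j\le2^{-k-3}$. The vectors $v_k$ then satisfy Definition 4. By Fatou's lemma it suffices to treat $k\le k_{\max}$, with bounds independent of $k_{\max}$. Let $\Gamma$ be the union of the corresponding sectors.

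Choose smooth functions $\varphi$ and $\psi$, supported in $|\xi|\le\frac12$ and $\frac14\le|\xi|\le4$ respectively, with $\varphi+\psi=1$ on $|\xi|\le2$. Put $f_{k,l}=\psi(2^{-l}D)f_{\Gamma_k}$. Theorem 2, Littlewood–Paley theory and Khintchine's inequality give

$$\Big\|\Big(\sum_{k,l}|f_{k,l}|^2\Big)^{1/2}\Big\|_q\lesssim\|f\|_q,\qquad1<q<\infty .\tag{13}$$

For $2^l\le t\le2^{l+1}$,

$$S_tf_\Gamma=\varphi(2^{-l}D)f_\Gamma+T^l_t\,\psi(2^{-l}D)f_\Gamma+\sum_k(S^{v_k}_t-T^l_t)f_{k,l}.\tag{14}$$

The first term is bounded by the Hardy–Littlewood maximal function of $f_\Gamma$. The supremum of the second over $l$ and $t$ is bounded in $L^p$ by Lemma 2 and Littlewood–Paley theory.

STEP 2: *The last term as an average of model sums.* Take $l=0$ first. Translate the vertical grid by $u\in[0,2^{k_{\max}}]$. The average over $u$ of $\mathbb E_n$, $n\le k_{\max}$, has symbol $\big(\sin(\pi2^n\xi_2)/(\pi2^n\xi_2)\big)^2$. Hence the average of $\Delta_k$ has symbol $\mu(2^{k-1}\xi_2)$, where

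$$\mu(z)=\frac{\sin^4\pi z}{(\pi z)^2}.$$

On the support of $\hat f_{k,0}$, the number $2^{k-1}\xi_2$ lies in a fixed compact subset of $(0,\frac14]$. We may therefore define $\hat g_k=\hat f_{k,0}/\mu(2^{k-1}\xi_2)$. Then $|g_k|\lesssim M_2f_{k,0}$, where $M_2$ is the maximal function in $x_2$.

Let $\eta_0:\mathbb R\to[0,1]$ be Lipschitz and $1$-periodic, with $\eta_0(0)=0$ and $\eta_0(\frac13)=1$. Put $\eta_{1/3}=1-\eta_0$. For $\tau\in\{0,\frac13\}$, take $\Omega=(\tau,\tau+4)$ and $\chi_k(t)=\eta_\tau(4^kt)$. Since $4^k\tau\equiv\tau\pmod1$, the function $\chi_k$ vanishes at the endpoints of the $k$-windows. We obtain model sums $Z_{\tau,u}$ such that, for $1\le t\le2$,

$$\sum_k(S^{v_k}_t-T_t)f_{k,0}=\sum_\tau2^{-k_{\max}}\int_0^{2^{k_{\max}}}Z_{\tau,u}(t)\,du .$$

For general $l$, apply this construction to $f(2^{-l}\cdot)$ and evaluate at $2^lx$. For fixed $\tau,u$, call the resulting functions $g_{k,l}$, $Z^l$ and $G^l$. By Minkowski's inequality it suffices to bound

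$$\mathcal Zf=\sup_l\sup_{t\in\Omega}|Z^l(t)|$$

on $L^p$, uniformly in $\tau$ and $u$.

STEP 3: *The $L^p$ bound.* Pointwise,

$$\sup_lG^l\lesssim\Big(\sum_{k,l}\Big(M_2\big[\sup_t|S^{v_k}_tg_{k,l}|+\sup_t|T^l_tg_{k,l}|\big]\Big)^2\Big)^{1/2}.$$

The Fefferman–Stein inequality, Lemmas 1 and 2, and (13) imply $\|\sup_lG^l\|_q\lesssim\|f\|_q$ for $1<q<\infty$. Also $\sum_{k,l}\|g_{k,l}\|_2^2\lesssim\|f\|_2^2$.

Let $f=1_U$ with $|U|<\infty$, and let $\Lambda>0$. Apply the rescaled Theorem 7 with $\lambda=\Lambda/(C\sqrt A)$, and sum over $l$. This gives

$$|\{\mathcal Z1_U>\Lambda\}|\lesssim_q\big(A^{q/2}\Lambda^{-q}+A2^{-A}\Lambda^{-2}\big)|U| .$$

Take $A=1+\lceil(p+3)|\log_2\Lambda|\rceil$. Use a fixed $q\in(1,p)$ when $\Lambda\le1$, and a fixed $q>p$ when $\Lambda>1$. The right side is then $O(\Lambda^{-p}|U|)$.

Thus the sublinear operator $\mathcal Z$ has restricted weak type $(p,p)$ for every $1<p<\infty$. Marcinkiewicz interpolation gives the strong bounds on simple functions. Each value $Z^l(t)(x)$ depends continuously on $f\in L^2$, so Fatou's lemma extends them to $L^2\cap L^p$. With (14), this proves the estimate for $C_P$.

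STEP 4: *The torus.* Let $F$ be a trigonometric polynomial, and fix finitely many values of $t$. Increasing them slightly does not change $S_tF$ and ensures that $\partial(tP)$ contains no lattice point. Let $\phi\ne0$ have $\hat\phi\in C_c^\infty$. For small $\epsilon$,

$$S_t\big(F\,\phi(\epsilon\,\cdot)\big)=(S_tF)\,\phi(\epsilon\,\cdot).$$

Apply the planar estimate, multiply by $\epsilon^{2/p}$, and let $\epsilon\to0$. Monotone convergence and density give the periodic maximal inequality. Since $S_tF=F$ for large $t$ when $F$ is a trigonometric polynomial, almost everywhere convergence follows. ∎

The proof uses both bounds on $\theta_{j+1}/\theta_j$, and its constants depend on $\kappa$. It makes no claim about the disc.

## Appendix A. Two Lemmas using the Carleson–Hunt Theorem

The first lemma is a routine application of Rubio de Francia's extrapolation method [22]. In the second, the scalar weak $(2,2)$ bound is a case of a theorem of Roos [21]. We obtain the form needed here from Calderón's transference idea [2] and the sharp function argument of [23]. In both lemmas the functions $h_j\in L^2$ have compactly supported Fourier transforms.

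**Lemma 1.** *Let $v_k$ be the normals in the proof of Theorem 8. For any indices $k_j$ and $1<p<\infty$,*

$$\Big\|\Big(\sum_j\sup_t|S^{v_{k_j}}_th_j|^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_j|h_j|^2\Big)^{1/2}\Big\|_p .$$

*Proof.* Denote the two square functions by $Y$ and $H$. Let $\mathfrak M$ be the maximal operator in the directions $v_k$, which is bounded on $L^q$, $q>1$, by Theorem 2. For $0\le\phi\in L^q$, the function

$$R\phi=\sum_{n\ge0}(2\|\mathfrak M\|_{q\to q})^{-n}\mathfrak M^n\phi$$

satisfies $\phi\le R\phi$, $\|R\phi\|_q\le2\|\phi\|_q$ and $\mathfrak MR\phi\lesssim R\phi$. Adding a small positive function to $\phi$, we may assume $R\phi>0$. For $|\gamma|\le1$, the weight $w=(R\phi)^\gamma$ is then uniformly in $A_2$ on almost every line parallel to any $v_k$. Theorem 1 gives $\int Y^2w\lesssim\int H^2w$.

For $p=2$, take $\gamma=0$. For $p>2$, take $\gamma=1$ and $q=(p/2)'$, and use duality. For $p<2$, take $q=p$ and $w=(RH)^{p-2}$. Then Hölder's inequality gives

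$$\int Y^p\le\Big(\int Y^2w\Big)^{p/2}\Big(\int(RH)^p\Big)^{1-p/2}\lesssim\int H^p .\qquad∎$$

**Lemma 2.** *For any integers $l_j$ and $1<p<\infty$,*

$$\Big\|\Big(\sum_j\sup_t|T^{l_j}_th_j|^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_j|h_j|^2\Big)^{1/2}\Big\|_p .$$

*Proof.* By continuity, rational $t$ suffice. We first bound $T^*h=\sup_{t\in\mathbb Q}|T_th|$ on $L^q$ for $1<q<\infty$. We have

$$m_t(\xi)=\frac12+\frac1{2\pi i}\lim_{\epsilon\to0}\int_{\epsilon<|s|<1/\epsilon}e^{2\pi is(t-\xi_1)}e^{-2\pi|s|\xi_2^2}\frac{ds}s ,$$

and the truncated integrals are uniformly bounded. Let $B_s$ be a two-sided Brownian motion, normalized by

$$\mathbf E\,e^{2\pi i\zeta(B_s-B_{s'})}=e^{-2\pi|s-s'|\zeta^2}.$$

For Schwartz $h$, Fourier inversion gives

$$T_th(x)=\frac{h(x)}2+\frac1{2\pi i}\lim_{\epsilon\to0}\mathbf E\int_{\epsilon<|s|<1/\epsilon}e^{2\pi its}\,h(x_1-s,\ x_2+B_{x_1-s}-B_{x_1})\frac{ds}s .$$

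Put $h_B(x)=h(x_1,x_2+B_{x_1})$, and let $C^\sharp$ act in the first variable. Then

$$T^*h(x)\le|h(x)|+\mathbf E\,(C^\sharp h_B)(x_1,x_2-B_{x_1}).$$

For each path, the maps $x\mapsto(x_1,x_2\pm B_{x_1})$ preserve Lebesgue measure. Theorem 1 and Minkowski's inequality give $\|T^*h\|_q\lesssim\|h\|_q$, and this extends to $L^q$ by density.

Away from the origin, $T_t$ has kernel $e^{2\pi itx_1}K(x)$, where

$$K(x)=\frac{1}{2\pi ix_1}\,(2|x_1|)^{-1/2}e^{-\pi x_2^2/(2|x_1|)} .$$

The function $K$ is smooth off the origin, and $K(r^2x_1,rx_2)=r^{-3}K(x)$. Consider the nested grid of rectangles $Q=4^n[i,i+1)\times2^n[j,j+1)$, and let $M$ be the strong maximal operator. For almost all $x,x'\in Q$,

$$\big|T^*(h1_{(3Q)^c})(x)-T^*(h1_{(3Q)^c})(x')\big|\le\int_{(3Q)^c}|K(x-y)-K(x'-y)|\,|h(y)|\,dy\lesssim\inf_QMh .$$

Let $F=T^*h$. Write $F_Q$ for its mean on $Q$, and $o(Q)$ for the mean of $|F-F_Q|$ on $Q$. The last estimate, together with the $L^q$ bound for $T^*(h1_{3Q})$, yields

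$$o(Q)\lesssim\inf_Q(M|h|^q)^{1/q}.$$

We now use the standard stopping argument for mean oscillations; compare [17]. Starting from $Q_0$, stop inside each $Q$ at the maximal grid rectangles on which the mean of $|F-F_Q|$ exceeds $2o(Q)$. Iterating produces a family $\mathcal Q$ with

$$|F-F_{Q_0}|\lesssim\sum_{Q\in\mathcal Q}o(Q)1_Q\quad\text{almost everywhere on }Q_0 .$$

The members of $\mathcal Q$ contain pairwise disjoint subsets of at least half their measure. Integrate against $\phi\ge0$ and let $Q_0$ exhaust each quadrant. Since $F\in L^2$, we have $F_{Q_0}\to0$, and so

$$\int(T^*h)\,\phi\lesssim\int(M|h|^q)^{1/q}\,M\phi .$$

The operator $M$ commutes with dilations, so the same inequality holds for $\sup_t|T^l_th|$, uniformly in $l$. Choose $1<q<\min(p,2)$ and apply it to pairs $(h_j,\phi_j)$ with $(\phi_j)\in L^{p'}(\ell^2)$. Hölder's inequality, the Fefferman–Stein inequality in each variable, and duality finish the proof. ∎
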